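\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{question}[equation]{Question}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exam}[equation]{Example}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\pp}[1]{\langle#1\rangle}
\newcommand{\MA}{\mathop{\mathrm{MA}}\nolimits}
\newcommand{\vol}{\mathop{\mathrm{vol}}\nolimits}
\newcommand{\ord}{\mathop{\mathrm{ord}}\nolimits}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
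\newcommand{\Bp}{\mathbb{B}_+}

\begin{document}

\title{On the $C^{2,1}$ regularity of the volume of big divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the volume function of any smooth complex projective variety is twice differentiable, with locally Lipschitz Hessian, on an explicit dense open subset of the big cone. This subset contains the interior of the movable cone, where the order of regularity is optimal. We also give a formula for the Hessian and determine its signature.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq2$. The volume of a graded linear series $W$ on $X$ is the number $\vol(W)=\limsup_k n!\,k^{-n}\dim W_k$. For birational $W$, Hisamoto \cite{His13} identified it with the Monge--Amp\`ere mass $\int_X\MA(P_W\varphi)$ of an equilibrium metric. Such series usually come in families, where one varies the line bundle or prescribes orders of vanishing along finitely many divisorial valuations. These series become complete on a blow-up. The dependence of the mass on the parameters is therefore governed by the function
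\[
\vol\colon N^1(X)_{\R}\to\R
\]
on a N\'eron--Severi space. The subject of this paper is the smoothness of this function.

The volume is continuous (\cite{Bou02}, \cite{Laz04}), and its $n$-th root is concave on the big cone. On surfaces it is locally piecewise polynomial, but on threefolds it need not be \cite{BKS04}. Ein, Lazarsfeld, Musta\c{t}\u{a}, Nakamaye and Popa asked which regularity holds in general, and conjectured analyticity on a ``large'' open subset of the big cone (\cite{ELMNP05}, Conjecture 2.18). Boucksom, Favre and Jonsson \cite{BFJ09} proved that $\vol$ is $C^1$ on the big cone, with derivative $n\pp{\alpha^{n-1}}$; see also \cite{LM09}. Answering a question of Filip, Lesieutre and Tosatti \cite{FLT23}, Cao and Tosatti \cite{CT25} improved this to local $C^{1,1}$ regularity. On the whole big cone one cannot do better, because the Hessian may jump when a divisor enters the base locus. We show that this is the only way in which it can jump, and that elsewhere the volume gains one full derivative.

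\begin{dfn}\label{wall}
For a big class $\alpha$, let $\Delta(\alpha)$ be the finite set of prime divisors contained in the augmented base locus $\Bp(\alpha)$. The {\em wall} of a prime divisor $E$ is the boundary, inside the big cone, of the open convex cone $\{\alpha\mid E\notin\Delta(\alpha)\}$. A {\em chamber} is a connected component of the complement of all walls in the big cone.
\end{dfn}

The walls form a locally finite family. Hence the union of the chambers is open, dense and of full measure in the big cone. The interior of the movable cone is a single chamber, the one where $\Delta(\alpha)=\emptyset$. Our main result is as follows; the positive intersection products $\pp{\alpha^p}$ are recalled in Section 2.

\begin{thm}\label{main}
On every chamber, the volume function is of class $C^2$ and its Hessian is locally Lipschitz. For $\alpha$ in a chamber and $\gamma\in N^1(X)_\R$,
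\begin{equation}\label{hessian}
\frac{d^2}{dt^2}\bigg|_{t=0}\vol(\alpha+t\gamma)=n(n-1)\,\sup_{\mu,\,Z}\ \pp{\alpha^{n-2}}\cdot(\mu^*\gamma+Z)^2 .
\end{equation}
Here $\mu\colon X'\to X$ runs over the birational morphisms from smooth projective varieties, and $Z$ over the $\R$-divisors on $X'$ such that $\mu_*Z$ is supported in $\Bp(\alpha)$.
\end{thm}

No finite generation and no Zariski decomposition is assumed. To our knowledge, even $C^2$ regularity on a dense open set was not known for general varieties of dimension at least three. For every $n\geq3$ the volume can fail to be $C^3$ in the interior of the movable cone (Example \ref{flop}), so the order of regularity on chambers is optimal. We make no claim about analyticity on smaller open sets.

Behind Theorem \ref{main} is an interior estimate whose constant is independent of the variety.

\begin{thm}\label{estimate}
There is a constant $C_n$, depending only on $n$, with the following property. Let $I$ be a bounded open interval. Suppose that $\alpha+t\gamma$ is big for $t\in I$ and that $\Delta(\alpha+t\gamma)$ does not depend on $t\in I$. Then $g(t):=\vol(\alpha+t\gamma)^{1/n}$ is locally $C^{2,1}$ on $I$, and for almost every $t$
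\[
\abs{g'''(t)}\leq \frac{C_n}{\dist(t,\partial I)}\,\abs{g''(t)} .
\]
\end{thm}

The estimate propagates the vanishing of $g''$ along a segment. Together with the strict concavity theorem of Lehmann and Xiao \cite{LX19}, this gives a Hodge index theorem for big classes.

\begin{thm}\label{signature}
At a class $\alpha$ in a chamber, the Hessian of $\vol$ has exactly one positive eigenvalue, and its kernel is spanned by the classes of the divisors in $\Delta(\alpha)$. In particular, on the interior of the movable cone:
\begin{itemize}
\item[$(1)$] the Hessian of $-\log\vol$ is a locally Lipschitz Riemannian metric;
\item[$(2)$] the map $\alpha\mapsto\pp{\alpha^{n-1}}$ is a locally $C^{1,1}$ diffeomorphism onto an open subset of $N_1(X)_\R$.
\end{itemize}
\end{thm}

Statement $(1)$ extends to the movable cone the Hessian metric of the ample cone, studied for example in \cite{Wil04}. The injectivity in $(2)$ is due to \cite{LX19}. For the masses considered in \cite{His13} we obtain the following.

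\begin{cor}\label{mass}
Let $L$ be a big line bundle with a smooth Hermitian metric $e^{-\varphi}$, and let $E$ be a prime divisor over $X$. Put $W^t_k:=\{s\in H^0(X,L^{\otimes k})\mid \ord_E s\geq kt\}$ and $T:=\sup\{t\mid \vol(W^t)>0\}$. Then
\[
t\mapsto\int_X\MA(P_{W^t}\varphi)
\]
is locally $C^{2,1}$ on the complement of a finite subset of $(0,T)$.
\end{cor}

Equivalently, the Duistermaat--Heckman measure of $\ord_E$ has a density which is locally $C^{1,1}$ on that set.

The proof has two steps. First we differentiate the orthogonality relation for positive products. This identifies the second derivative with the solution of the variational problem (\ref{hessian}). Then we compare the volume on $X$ with the volumes on a flag of complete intersections, cut out by a Fujita approximation of $\alpha$. On the surface of the flag the volume lies below a quadratic polynomial, and a differential inequality lifts this bound one dimension at a time, with a cubic error. The second step is modelled on the method of inner parallel bodies of Bol \cite{Bol43} and Diskant (see \cite{Sch14}, Chapter 7), which was brought into algebraic geometry in \cite{BFJ09}. Quadratic forms on the space of divisors over $X$, of the kind appearing in (\ref{hessian}), were used by Dang and Favre \cite{DF21} for a different purpose.

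Because of the complete intersections, our argument is confined to algebraic classes. For the first-order theory of transcendental classes see \cite{WN19} and \cite{Tos26}.

\begin{question}
Does Theorem \ref{estimate} hold for big $(1,1)$-classes on a compact K\"ahler manifold?
\end{question}

Sections 2 and 3 collect what we need about positive products and base loci. Section 4 computes the second derivative. Theorems \ref{main} and \ref{estimate} are proved in Section 5, and Theorem \ref{signature} and Corollary \ref{mass} in Section 6.

\section{Positive intersection products}

A {\em model} is a smooth projective variety with a birational morphism to $X$. We identify classes and $\R$-divisors on a model with their pull-backs to higher models. Any finite number of them can then be added, compared and intersected.

\begin{dfn}
An {\em approximation} of a big class $\alpha$ is an effective $\Q$-divisor $F$ on a model such that $P=\alpha-F$ is nef. We usually refer to it by the letter $P$. The approximation $\alpha-F'$ is {\em finer} than $\alpha-F$ if $F'\leq F$.
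\end{dfn}

Two approximations $F_1,F_2$ have a common refinement. Indeed, take $m$ such that the $mF_i$ are integral, and pass to a model on which $\mathcal{O}(-mF_1)+\mathcal{O}(-mF_2)=\mathcal{O}(-mF)$ for a $\Q$-divisor $F$. The effective divisors $F_1-F$ and $F_2-F$ are disjoint. Every curve has nonnegative degree on one of them, so $\alpha-F$ is nef.

Let $P_i$ be approximations of big classes $\alpha_i$ for $1\leq i\leq p$, and let $\beta_{p+1},\dots,\beta_n$ be nef classes on a model. The numbers $P_1\cdots P_p\cdot\beta_{p+1}\cdots\beta_n$ are bounded, and they increase as the $P_i$ are refined. Their limit is the {\em positive intersection product}
\[
\pp{\alpha_1\cdots\alpha_p}\cdot\beta_{p+1}\cdots\beta_n .
\]
By multilinearity the limit exists for arbitrary classes $\beta_j$. It does not change when $X$ is replaced by a model.

\begin{thm}[\cite{BFJ09}, Section 2 and Theorems A and B]\label{BFJ}\
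\begin{itemize}
\item[$(1)$] The positive product is symmetric and continuous in the big classes $\alpha_i$. When the $\beta_j$ are nef, it is homogeneous and concave in each $\alpha_i$.
\item[$(2)$] We have $\vol(\alpha)=\pp{\alpha^n}=\pp{\alpha^{n-1}}\cdot\alpha$. The volume is $C^1$ on the big cone, and its derivative at $\alpha$ in the direction $\gamma$ is $n\pp{\alpha^{n-1}}\cdot\gamma$.
\item[$(3)$] If $\alpha$ is a big rational class and $E$ is a prime divisor, then $\pp{\alpha^{n-1}}\cdot E$ is the restricted volume $\vol_{X|E}(\alpha)$.
\end{itemize}
\end{thm}

By $(3)$ and continuity, every big real class satisfies
\begin{equation}\label{restriction}
\pp{\alpha^{n-1}}\cdot E\leq\vol(\alpha|_E).
\end{equation}
We also use the Hodge index inequality
\begin{equation}\label{hodge}
(P^{n-2}\cdot\xi^2)\,(P^n)\leq(P^{n-1}\cdot\xi)^2\qquad(P\text{ nef},\ \xi\text{ arbitrary}),
\end{equation}
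and the Khovanskii--Teissier inequalities (\cite{Laz04}, Section 1.6). Applied to approximations, the latter have two consequences. The sequence $i\mapsto\pp{\beta^i\alpha^{n-1-i}}\cdot H$ is log-concave for $\alpha,\beta$ big and $H$ ample. Moreover
\begin{equation}\label{KT}
\vol(\beta)\leq\frac{(P^{n-1}\cdot\beta)^n}{(P^n)^{n-1}}\qquad(P\text{ ample},\ \beta\text{ pseudoeffective}).
\end{equation}

Positive products are not multilinear in the $\alpha_i$. Nevertheless the Leibniz rule holds for their one-sided derivatives.

\begin{lem}\label{leibniz}
Suppose that $\alpha_t=\alpha+t\gamma$ is big for $\abs{t}\leq1$. For every class $H$ on a model, the limit
\[
\ell(H):=\lim_{\sigma\downarrow0}\frac{\pp{\alpha_\sigma\alpha^{n-2}}\cdot H-\pp{\alpha^{n-1}}\cdot H}{\sigma}
\]
exists, and
\[
\lim_{\sigma\downarrow0}\frac{\pp{\alpha_\sigma^{n-1}}\cdot H-\pp{\alpha^{n-1}}\cdot H}{\sigma}=(n-1)\,\ell(H).
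\]
\end{lem}

\begin{proof}
By linearity we may assume that $H$ is ample. Put $m_i(\sigma):=\pp{\alpha_\sigma^i\alpha^{n-1-i}}\cdot H$. These numbers are positive, and they tend to $m_0$ as $\sigma\to0$. The function $m_1$ is concave on $[-1,1]$, so $\ell(H)$ exists and is finite. It suffices to prove that $(m_{i+1}-m_i)/\sigma\to\ell(H)$ for $0\leq i\leq n-2$.

Log-concavity gives $m_{i+1}-m_i\leq m_i(m_1-m_0)/m_0$. Hence the upper limit is at most $\ell(H)$. For $0<\sigma<\tau\leq1$, concavity in a single factor gives
\[
\frac{m_{i+1}(\sigma)-m_i(\sigma)}{\sigma}\geq
\frac{\pp{\alpha_\tau\alpha_\sigma^i\alpha^{n-2-i}}\cdot H-\pp{\alpha_\sigma^i\alpha^{n-1-i}}\cdot H}{\tau}.
\]
As $\sigma\to0$, the right hand side tends to $(m_1(\tau)-m_0)/\tau$. Letting $\tau\to0$, we see that the lower limit is at least $\ell(H)$.
\end{proof}

\section{The chambers of the big cone}

We use the following properties of $\Bp$, proved in \cite{ELMNP06}, Section 1. It is invariant under positive scaling, and $\Bp(\alpha+\beta)\subseteq\Bp(\alpha)\cup\Bp(\beta)$. We have $\Bp(\alpha')\subseteq\Bp(\alpha)$ for all $\alpha'$ near $\alpha$. Finally, $\Bp(\alpha)$ is the stable base locus of any $\Q$-divisor in the class $\alpha-H$, whenever $H$ is a sufficiently small ample class and $\alpha-H$ is rational.

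It follows that the cones in Definition \ref{wall} are open and convex. It also follows that a small neighbourhood of $\alpha$ meets only the walls of the divisors in $\Delta(\alpha)$. The set $\Delta$ is constant on each chamber.

\begin{dfn}
An $\R$-divisor $Z$ on a model $\mu\colon X'\to X$ is {\em null for $\alpha$} if every component of $\mu_*Z$ belongs to $\Delta(\alpha)$.
\end{dfn}

These are the divisors that occur in (\ref{hessian}). The notion is stable under pull-back and depends only on $\Delta(\alpha)$.

\begin{lem}\label{null}
Let $\alpha$ be big.
\begin{itemize}
\item[$(1)$] If $Z$ is null for $\alpha$, then $\pp{\alpha^{n-1}}\cdot Z=0$.
\item[$(2)$] There is an approximation $\alpha-F$ with $F$ null for $\alpha$.
\end{itemize}
\end{lem}

\begin{proof}
If $E$ is exceptional over $X$, then $\vol(\alpha+tE)=\vol(\alpha)$ for $t\geq0$. So $\pp{\alpha^{n-1}}\cdot E=0$ by Theorem \ref{BFJ} $(2)$. If $E\in\Delta(\alpha)$, then $\vol_{X|E}(\alpha-H)=0$ for small ample $H$ with $\alpha-H$ rational. So $\pp{\alpha^{n-1}}\cdot E=0$ by Theorem \ref{BFJ} $(3)$ and continuity. A null divisor is a linear combination of divisors of these two kinds, which proves $(1)$.

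For $(2)$, take $H$ as above and resolve the base ideal of a sufficiently divisible multiple of $\alpha-H$. This gives $\alpha-H=M+F$, where $M$ is semiample and $F\geq0$ maps into $\Bp(\alpha)$. The class $\alpha-F=M+H$ is nef.
\end{proof}

Two toric examples show that Theorem \ref{main} is sharp.

\begin{exam}
On the blow-up of $\mathbb{P}^2$ at a point, $\vol(H-tE)=1-\max(t,0)^2$ for $t<1$. The second derivative jumps at $t=0$, on the wall of $E$.
\end{exam}

\begin{exam}\label{flop}
Let $X$ be the blow-up of $\mathbb{P}^3$ at two points. The interior of the movable cone consists of the classes $dH-m_1E_1-m_2E_2$ with $0<m_1,m_2<d$. The associated polytope is a simplex with two corners cut off, and inclusion--exclusion gives
\[
\vol=d^3-m_1^3-m_2^3+\max(m_1+m_2-d,\,0)^3 .
\]
This function is not $C^3$. Taking the product with $\mathbb{P}^{n-3}$ gives an example in each dimension $n\geq3$.
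\end{exam}

\begin{rem}
It matters that the linear series are complete. By \cite{KLM13}, the volume function of a general multigraded linear series can be, up to scaling, any continuous homogeneous function with concave $n$-th root.
\end{rem}

\section{The second derivative}

In this section we assume that
\begin{equation}\label{segment}
\alpha_t=\alpha+t\gamma\ \text{ is big and }\ \Delta(\alpha_t)=\Delta(\alpha)\quad\text{for }\abs{t}\leq1 .
\end{equation}
The word ``null'' then has the same meaning for all the $\alpha_t$. By Lemma \ref{null}, we can fix approximations $\alpha_1-N_+$ and $\alpha_{-1}-N_-$ with $N_\pm$ null. Their average is an approximation of $\alpha$. From now on we consider only approximations $P=\alpha-F$ with
\begin{equation}\label{Fbound}
P^n>0,\qquad F\leq\tfrac12(N_++N_-).
\end{equation}
Both conditions hold for all sufficiently fine $P$. Put
\[
f(t):=\vol(\alpha_t),\qquad Q:=\sup_{Z\ \mathrm{null}}\ \pp{\alpha^{n-2}}\cdot(\gamma+Z)^2 .
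\]

\begin{prop}\label{second}\
\begin{itemize}
\item[$(1)$] The function $f'$ is differentiable at $0$, and $f''(0)=n(n-1)Q$.
\item[$(2)$] Let $N\geq N_++N_-$ be a null $\Q$-divisor and let $\varepsilon>0$. Every sufficiently fine approximation $P$ of $\alpha$ satisfies
\[
P^{n-2}\cdot(\gamma+Z)^2\leq Q+\varepsilon
\]
for all $\R$-divisors $Z$, on all models, such that $-N\leq Z\leq N$.
\end{itemize}
\end{prop}

The point of $(2)$ is that $Z$ is allowed to depend on $P$.

\begin{proof}
Let $\ell$ be the functional of Lemma \ref{leibniz}, and let $N$ be as in $(2)$. Since $f'(t)=n\pp{\alpha_t^{n-1}}\cdot\gamma$, the right derivative of $f'$ at $0$ is $n(n-1)\ell(\gamma)$. By (\ref{segment}) and Lemma \ref{null}, $\pp{\alpha_\sigma^{n-1}}\cdot N=0$ for all $\sigma\in[0,1]$. So Lemma \ref{leibniz} gives $\ell(N)=0$, that is,
\begin{equation}\label{littleo}
\pp{\alpha_\sigma\alpha^{n-2}}\cdot N=o(\sigma)\qquad(\sigma\downarrow0).
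\end{equation}

Fix a rational number $\sigma\in(0,1)$. If $P=\alpha-F$ is an approximation of $\alpha$, then $(1-\sigma)F+\sigma N_+$ is an approximation of $\alpha_\sigma$. Let $P_\sigma=\alpha_\sigma-F_\sigma$ be any finer one, and put
\[
z:=\frac{F-F_\sigma}{\sigma},\qquad u:=\frac{P_\sigma-P}{\sigma}=\gamma+z .
\]
The divisor $z$ is null. We have $F-N_+\leq z\leq F/\sigma$, so
\[
-N\leq z\leq N/\sigma .
\]
Write $(\xi,\eta):=P^{n-2}\cdot\xi\cdot\eta$, and put $\delta:=(P,N)$ and $\delta_\sigma:=(P_\sigma,N)$. Since $P$ and $P_\sigma$ are nef, for $-N\leq Z\leq N$ we get
\begin{equation}\label{pairings}
(u,Z)\leq\frac{\delta_\sigma+\delta}{\sigma},\qquad
(u,z)\geq-\frac{\delta_\sigma}{\sigma}-\frac{\delta}{\sigma^2},\qquad
\abs{(P,Z-z)}\leq\frac{2\delta}{\sigma}.
\end{equation}
Expanding $\gamma+Z=u+(Z-z)$ gives
\[
(\gamma+Z,\gamma+Z)=(u,\gamma)+2(u,Z)-(u,z)+(Z-z,Z-z).
\]
We bound the last term by (\ref{hodge}) and use (\ref{pairings}). The result is
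\begin{equation}\label{upper}
(\gamma+Z,\gamma+Z)\leq(u,\gamma)+\frac{3\delta_\sigma}{\sigma}+\frac{3\delta}{\sigma^2}+\frac{4\delta^2}{\sigma^2P^n}.
\end{equation}
The right hand side does not involve $Z$. Keeping $\sigma$ fixed, refine $P$ and then $P_\sigma$. We have $P^n\to\vol(\alpha)$ and
\[
\delta\to0,\qquad
\delta_\sigma\to\pp{\alpha_\sigma\alpha^{n-2}}\cdot N,\qquad
(u,\gamma)\to\frac{\pp{\alpha_\sigma\alpha^{n-2}}\cdot\gamma-\pp{\alpha^{n-1}}\cdot\gamma}{\sigma}.
\]
By (\ref{littleo}), the limit of the right hand side of (\ref{upper}) tends to $\ell(\gamma)$ as $\sigma\to0$. This proves $(2)$ with $\ell(\gamma)$ in place of $Q$. Any given null divisor lies between $-N$ and $N$ for a suitable $N$. Hence $Q\leq\ell(\gamma)$.

For the reverse inequality, note that $Q\geq\pp{\alpha^{n-2}}\cdot u^2$, because $z$ is null. Write $\sigma^2u^2=P_\sigma^2-2P_\sigma P+P^2$. For $i=0,1,2$ we have
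\[
P^{n-2}\cdot P_\sigma^iP^{2-i}\leq\pp{\alpha^{n-2}}\cdot P_\sigma^iP^{2-i}\leq\pp{\alpha_\sigma^i\alpha^{n-i}},
\]
and the left hand side converges to the right hand side under refinement. So $\pp{\alpha^{n-2}}\cdot u^2-(u,u)\to0$ for fixed $\sigma$. By (\ref{pairings}),
\[
(u,u)=(u,\gamma)+(u,z)\geq(u,\gamma)-\frac{\delta_\sigma}{\sigma}-\frac{\delta}{\sigma^2}.
\]
Refining, and then letting $\sigma\to0$, we obtain $Q\geq\ell(\gamma)$.

Thus $(2)$ holds, and the right derivative of $f'$ at $0$ is $n(n-1)Q$. Null divisors form a vector space, so $Q$ is unchanged when $\gamma$ is replaced by $-\gamma$. The left derivative therefore has the same value.
\end{proof}

Taking $Z=0$, and using the concavity of $f^{1/n}$, we find
\begin{equation}\label{bounded}
n(n-1)\pp{\alpha^{n-2}}\cdot\gamma^2\leq f''(0)\leq\frac{n-1}{n}\,\frac{f'(0)^2}{f(0)} .
\end{equation}
Both bounds are continuous in $\alpha$ on the big cone.

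\section{Proof of Theorems \ref{main} and \ref{estimate}}

The key to the third derivative is the following inequality on a fixed variety. Define
\[
c_2:=0,\qquad c_3:=3,\qquad c_k:=\binom k2+\frac{k}{k-3}\,c_{k-1}\quad(k\geq4).
\]

\begin{prop}\label{key}
Let $Y$ be a smooth projective variety of dimension $n$ and $P$ a nef and big class on $Y$. Let $x$ be a class such that $P+x=A+G$, where $A$ is nef and $G$ is an effective $\R$-divisor. Given $q\in\R$ and $\kappa\geq0$, put
\[
a:=P^n,\qquad b:=P^{n-1}\cdot x,\qquad T_k(t):=a+kbt+\binom k2qt^2 .
\]
Assume that
\begin{itemize}
\item[$(\mathrm{i})$] $P^{n-2}\cdot(x-D)^2\leq q$ for every $\R$-divisor $D$ with $0\leq D\leq G$;
\item[$(\mathrm{ii})$] $a(1+b/a)^k\leq T_k(1)+\binom k2\kappa$ for $3\leq k\leq n$.
\end{itemize}
Then $\vol(P+tx)\leq T_n(t)+c_n\kappa t^3$ for $0\leq t\leq1$.
\end{prop}

\begin{proof}
The divisors $D$ in $(\mathrm{i})$ form a compact set. So the hypotheses survive if we add a small ample class to $P$ and $A$, and slightly increase $q$ and $\kappa$. By continuity we may therefore assume that $P$ is ample and rational. Choose $m$ such that $mP$ is the class of a very ample line bundle. Cutting successively with general members of its linear system, we get a flag
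\[
Y=Y_n\supset Y_{n-1}\supset\dots\supset Y_2 .
\]
By Bertini's theorem each $Y_k$ is smooth, irreducible of dimension $k$, and not contained in the support of $G$. Moreover, the prime components of $G$ cut out pairwise distinct reduced irreducible curves on $Y_2$. Put
\[
v_k(t):=m^{k-n}\vol\big((P+tx)|_{Y_k}\big),\qquad e_k:=v_k-T_k .
\]
The class $P+tx=(1-t)P+tA+tG$ is big on each $Y_k$ for $0\leq t<1$. So $v_k$ is $C^1$ on $[0,1)$ and continuous on $[0,1]$. We prove $e_k(t)\leq c_k\kappa t^3$ by induction on $k$.

Let $k=2$ and $t<1$. The class $(1-t)P+tA$ is nef, so the negative part in the Zariski decomposition of $(P+tx)|_{Y_2}$ is at most $tG|_{Y_2}$. By the choice of the flag, it equals $tD|_{Y_2}$ for some $0\leq D\leq G$. Since $P^{n-1}\cdot D\geq0$, hypothesis $(\mathrm{i})$ gives
\[
v_2(t)=P^{n-2}\cdot\big(P+t(x-D)\big)^2\leq a+2bt+qt^2=T_2(t).
\]

Let $k\geq3$, and write $\beta:=(P+tx)|_{Y_k}$. The divisor $Y_{k-1}\subset Y_k$ has class $mP$. By Theorem \ref{BFJ} $(2)$ and (\ref{restriction}) on $Y_k$,
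\[
v_k-\frac tk\,v_k'=m^{k-n}\pp{\beta^{k-1}}\cdot(\beta-tx)=m^{k-1-n}\pp{\beta^{k-1}}\cdot Y_{k-1}\leq v_{k-1}.
\]
The polynomials $T_k$ satisfy the corresponding identity $T_k-\frac tkT_k'=T_{k-1}$. Subtracting, we get
\[
\big(t^{-k}e_k\big)'\geq-k\,t^{-k-1}e_{k-1}\qquad(0<t<1).
\]
By (\ref{KT}) on $Y_k$ we have $v_k(1)\leq a(1+b/a)^k$. Hence $e_k(1)\leq\binom k2\kappa$ by $(\mathrm{ii})$. Integration from $t$ to $1$ now gives
\[
e_k(t)\leq\binom k2\kappa\,t^k+k\,t^k\int_t^1s^{-k-1}e_{k-1}(s)\,ds .
\]
For $k=3$ the integral is nonpositive, so $e_3(t)\leq3\kappa t^3$. For $k\geq4$, the induction hypothesis bounds the integral by $c_{k-1}\kappa\,t^{3-k}/(k-3)$. Thus $e_k(t)\leq c_k\kappa t^3$.
\end{proof}

Applying this to the approximations of $\alpha$, we obtain a one-sided Taylor formula.

\begin{prop}\label{taylor}
Assume $(\ref{segment})$ and put $g(t):=\vol(\alpha_t)^{1/n}$. There is a constant $K_n$, depending only on $n$, such that
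\[
g(t)\leq g(0)+g'(0)\,t+\tfrac12g''(0)\,t^2+K_n\abs{g''(0)}\abs{t}^3\qquad\text{for }\abs{t}\leq\tfrac13 .
\]
\end{prop}

\begin{proof}
We keep the notation of Section 4. Suppose first that $\pp{\alpha^{n-1}}\cdot\gamma=0$. Then $f'(0)=0$, and $Q\leq0$ by (\ref{bounded}). We claim that
\begin{equation}\label{primitive}
f(t)\leq f(0)+\binom n2Qt^2+c_n\abs{Q}\abs{t}^3\qquad\text{for }\abs{t}\leq1 .
\end{equation}
By symmetry and continuity it suffices to treat rational $t\in(0,1)$.

Put $x:=\gamma+N_-$ and $N:=N_++N_-$. For an approximation $P=\alpha-F$ satisfying (\ref{Fbound}), we have
\[
P+x=(\alpha_1-N_+)+G,\qquad 0\leq G:=N-F\leq N,
\]
and the class $\alpha_1-N_+$ is nef. If $0\leq D\leq G$, then $x-D=\gamma+Z$ with $Z=N_--D$, and $-N\leq Z\leq N$.

Fix $\varepsilon>0$. By Proposition \ref{second} $(2)$, hypothesis $(\mathrm{i})$ of Proposition \ref{key} holds with $q=Q+\varepsilon$ for all sufficiently fine $P$. Under refinement, $a\to f(0)$ and $b\to\pp{\alpha^{n-1}}\cdot(\gamma+N_-)=0$. So hypothesis $(\mathrm{ii})$ holds with $\kappa=\abs{Q}+\varepsilon$ for all sufficiently fine $P$. For such $P$ we conclude that
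\begin{equation}\label{approxbound}
\vol(P+tx)\leq a+nbt+\binom n2(Q+\varepsilon)t^2+c_n(\abs{Q}+\varepsilon)t^3 .
\end{equation}

Now let $P_t=\alpha_t-F_t$ be any approximation of $\alpha_t$. Since $(1+t)\alpha=\alpha_t+t\alpha_{-1}$, the divisor $(F_t+tN_-)/(1+t)$ is an approximation of $\alpha$. If $P$ is finer than this one, then $P+tx-P_t$ is the class of the effective divisor $F_t+tN_--F$. Hence $P_t^n\leq\vol(P+tx)$. We insert this into (\ref{approxbound}), refine $P$, refine $P_t$, and let $\varepsilon\to0$. This proves (\ref{primitive}).

Put $c:=c_n/(n(n-1))$. Concavity of the $n$-th root gives $g(t)\leq g(0)+\lambda(f(t)-f(0))$, where $\lambda=g(0)/(nf(0))$. Since $f'(0)=0$, we also have $g''(0)=\lambda f''(0)$. So (\ref{primitive}) yields
\begin{equation}\label{primitiveg}
g(t)\leq g(0)+\tfrac12g''(0)\,t^2+c\abs{g''(0)}\abs{t}^3\qquad\text{for }\abs{t}\leq1 .
\end{equation}

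For a general $\gamma$ we use homogeneity. Put $p:=(\pp{\alpha^{n-1}}\cdot\gamma)/\vol(\alpha)$ and $\gamma_0:=(\gamma-p\alpha)/2$. Then $\pp{\alpha^{n-1}}\cdot\gamma_0=0$, and $\abs{p}\leq1$ because $\alpha\pm\gamma$ are big. For $\abs{\tau}\leq1$, the class $\alpha+\tau\gamma_0$ is a positive multiple of some $\alpha_t$ with $\abs{t}\leq1$. So $\gamma_0$ satisfies (\ref{segment}), and (\ref{primitiveg}) applies to $g_0(\tau):=\vol(\alpha+\tau\gamma_0)^{1/n}$. We have
\[
g(t)=(1+pt)\,g_0\Big(\frac{2t}{1+pt}\Big),\qquad g'(0)=p\,g(0),\qqu\quad g''(0)=4g_0''(0).
\]
For $\abs{t}\leq1/3$ it follows that
\[
g(t)\leq g(0)+g'(0)\,t+\frac{g''(0)\,t^2}{2(1+pt)}+\frac{2c\abs{g''(0)}\abs{t}^3}{(1+pt)^2}.
\]
Since $1+pt\geq2/3$, the proposition holds with $K_n=1+5c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{estimate}]
Put $r(t):=\dist(t,\partial I)$. We apply the preceding results at the class $\alpha+t\gamma$, in the direction $r\gamma$ with $0<r<r(t)$. By Proposition \ref{second} and (\ref{bounded}), $g'$ is differentiable at every point of $I$ and $g''$ is locally bounded. Hence $g'$ is locally Lipschitz, and $g''$ is also its derivative in the sense of distributions. By Proposition \ref{taylor},
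\[
g(t+h)\leq g(t)+g'(t)\,h+\tfrac12g''(t)\,h^2+K(t)\abs{h}^3,\qquad K(t):=K_n\frac{\abs{g''(t)}}{r(t)},
\]
whenever $\abs{h}<r(t)/3$.

Convolve this inequality in $t$ with a nonnegative mollifier $\rho$. On a compact subinterval and for small $h$, the smooth function $g*\rho$ satisfies the same inequality, with $K*\rho$ in place of $K$. Comparing with its Taylor expansion as $h\to0$ from either side, we get
\[
\abs{(g*\rho)'''}\leq6\,K*\rho .
\]
Now let $\rho$ tend to the Dirac mass. The distribution $g'''$ is a locally bounded function, and $\abs{g'''}\leq6K$ almost everywhere. This is the theorem, with $C_n=6K_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\gamma$. By Theorem \ref{estimate} and (\ref{bounded}), the third derivative of $\vol^{1/n}$ along the lines parallel to $\gamma$ is bounded, locally uniformly on the chamber. So the distribution $\partial_\gamma^3\vol^{1/n}$ is locally bounded there. The cubes $\partial_\gamma^3$ span the homogeneous constant coefficient operators of order three. Hence all third partial derivatives of $\vol^{1/n}$ are locally bounded. This means that $\vol^{1/n}$, and therefore $\vol$, is locally $C^{2,1}$. Formula (\ref{hessian}) is Proposition \ref{second} $(1)$, applied to a small multiple of $\gamma$.
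\end{proof}

\section{Nondegeneracy of the Hessian and Monge--Amp\`ere mass}

We write $\alpha=P_\sigma(\alpha)+N_\sigma(\alpha)$ for the divisorial Zariski decomposition of a big class (\cite{Bou04}, \cite{Nak04}). In this section only, the subscript $\sigma$ is Nakayama's symbol and not a parameter. We have $\vol(P_\sigma(\alpha))=\vol(\alpha)$. The components of $N_\sigma(\alpha)$ belong to $\Delta(\alpha)$, and their classes are linearly independent. We need the following equality case of log-concavity.

\begin{thm}[\cite{LX19}]\label{LX}
If big classes $\alpha,\beta$ satisfy $\vol(\alpha+\beta)^{1/n}=\vol(\alpha)^{1/n}+\vol(\beta)^{1/n}$, then $P_\sigma(\alpha)$ and $P_\sigma(\beta)$ are proportional.
\end{thm}

\begin{proof}[Proof of Theorem \ref{signature}]
Let $\mathcal{H}$ be the Hessian of $\vol$ at $\alpha$. By homogeneity,
\[
\mathcal{H}(\alpha,\gamma)=n(n-1)\pp{\alpha^{n-1}}\cdot\gamma .
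\]
Thus $\mathcal{H}(\alpha,\alpha)>0$. By (\ref{bounded}), $\mathcal{H}$ is negative semidefinite on the $\mathcal{H}$-orthogonal complement of $\alpha$. So it has exactly one positive eigenvalue. If $E\in\Delta(\alpha)$, the derivative of $\vol$ in the direction $E$ vanishes on the whole chamber, by Lemma \ref{null}. Hence $E$ lies in the kernel of $\mathcal{H}$.

Conversely, let $\gamma$ lie in the kernel, and put $g(t):=\vol(\alpha+t\gamma)^{1/n}$. Then $g'(0)=g''(0)=0$. Near $0$, the function $g''$ is Lipschitz and satisfies $\abs{g'''}\leq C\abs{g''}$, by Theorem \ref{estimate}. Gronwall's lemma shows that $g''$ vanishes near $0$, so $g$ is constant there. For small $t\neq0$, Theorem \ref{LX} then shows that $P_\sigma(\alpha+t\gamma)$ and $P_\sigma(\alpha)$ are proportional. They have the same volume, so they are equal. Therefore
\[
t\gamma=N_\sigma(\alpha+t\gamma)-N_\sigma(\alpha)
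\]
lies in the span of $\Delta(\alpha)$.

Now let $\alpha$ be in the interior of the movable cone, so that $\mathcal{H}$ is nondegenerate. Write an arbitrary class as $\gamma=p\alpha+\gamma_0$ with $\pp{\alpha^{n-1}}\cdot\gamma_0=0$. The Hessian of $-\log\vol$ takes the value
\[
np^2-\mathcal{H}(\gamma_0,\gamma_0)/\vol(\alpha)
\]
on $\gamma$, and this is positive for $\gamma\neq0$. Together with Theorem \ref{main}, this proves $(1)$.

The map in $(2)$ is locally $C^{1,1}$, and its differential $\mathcal{H}/n$ is invertible. It remains to check injectivity. By $(1)$, the function $-\log\vol$ is strictly convex on the interior of the movable cone. So its gradient $-n\pp{\alpha^{n-1}}/\vol(\alpha)$ determines $\alpha$. If $\pp{\alpha^{n-1}}=\pp{\beta^{n-1}}$, then the gradients at $\alpha$ and $\beta$ are positively proportional. The gradient is homogeneous of degree $-1$, so $\beta$ is a positive multiple of $\alpha$. Since $n\geq2$, this multiple is $1$.
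\end{proof}

\begin{proof}[Proof of Corollary \ref{mass}]
Take a model on which $E$ is a divisor, and put $\beta_t:=L-tE$ there. For $0<t<T$ the class $\beta_t$ is big, and the series $W^t$ is birational. By \cite{His13}, Theorem 1.3,
\[
\int_X\MA(P_{W^t}\varphi)=\vol(W^t)=\vol(\beta_t).
\]
For $s<t$ we have $\beta_s=\beta_t+(t-s)E$, so $\Bp(\beta_s)\subseteq\Bp(\beta_t)\cup E$. Hence the sets $\Delta(\beta_t)\setminus\{E\}$ increase with $t$. Their cardinality is at most the Picard number of the model, because $\Delta(\beta_t)$ is the set of components of $N_\sigma(\beta_t-H)$ for a small ample class $H$. By convexity, the values of $t$ with $E\notin\Delta(\beta_t)$ form an interval.

Thus, after removing finitely many points, $(0,T)$ is a union of open intervals on each of which $\Delta(\beta_t)$ is constant. Theorem \ref{estimate} applies to each of them.
\end{proof}

\begin{thebibliography}{ELMNP06}

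\bibitem[BKS04]{BKS04} T. Bauer, A. K\"uronya and T. Szemberg, {\em Zariski chambers, volumes, and stable base loci}, J. Reine Angew. Math. {\bf 576} (2004), 209--233.

\bibitem[Bol43]{Bol43} G. Bol, {\em Beweis einer Vermutung von H. Minkowski}, Abh. Math. Sem. Univ. Hamburg {\bf 15} (1943), 37--56.

\bibitem[Bou02]{Bou02} S. Boucksom, {\em On the volume of a line bundle}, Internat. J. Math. {\bf 13} (2002), 1043--1063.

\bibitem[Bou04]{Bou04} S. Boucksom, {\em Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 37} (2004), 45--76.

\bibitem[BFJ09]{BFJ09} S. Boucksom, C. Favre and M. Jonsson, {\em Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. {\bf 18} (2009), 279--308.

\bibitem[CT25]{CT25} J. Cao and V. Tosatti, {\em Regularity of the volume function}, arXiv:2505.14495.

\bibitem[DF21]{DF21} N.-B. Dang and C. Favre, {\em Spectral interpretations of dynamical degrees and applications}, Ann. of Math. {\bf 194} (2021), 299--359.

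\bibitem[ELMNP05]{ELMNP05} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye and M. Popa, {\em Asymptotic invariants of line bundles}, Pure Appl. Math. Q. {\bf 1} (2005), 379--403.

\bibitem[ELMNP06]{ELMNP06} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye and M. Popa, {\em Asymptotic invariants of base loci}, Ann. Inst. Fourier {\bf 56} (2006), 1701--1734.

\bibitem[FLT23]{FLT23} S. Filip, J. Lesieutre and V. Tosatti, {\em The volume of a divisor and cusp excursions of geodesics in hyperbolic manifolds}, arXiv:2312.01012.

\bibitem[His13]{His13} T. Hisamoto, {\em On the volume of graded linear series and Monge--Amp\`ere mass}, Math. Z. {\bf 275} (2013), 233--243; arXiv:1201.4236.

\bibitem[KLM13]{KLM13} A. K\"uronya, V. Lozovanu and C. Maclean, {\em Volume functions of linear series}, Math. Ann. {\bf 356} (2013), 635--652.

\bibitem[Laz04]{Laz04} R. Lazarsfeld, {\em Positivity in algebraic geometry I, II}, Springer, 2004.

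\bibitem[LM09]{LM09} R. Lazarsfeld and M. Musta\c{t}\u{a}, {\em Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 783--835.

\bibitem[LX19]{LX19} B. Lehmann and J. Xiao, {\em Positivity functions for curves on algebraic varieties}, Algebra Number Theory {\bf 13} (2019), 1243--1279.

\bibitem[Nak04]{Nak04} N. Nakayama, {\em Zariski-decomposition and abundance}, MSJ Memoirs {\bf 14}, 2004.

\bibitem[Sch14]{Sch14} R. Schneider, {\em Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem[Tos26]{Tos26} V. Tosatti, {\em Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

\bibitem[Wil04]{Wil04} P. M. H. Wilson, {\em Sectional curvatures of K\"ahler moduli}, Math. Ann. {\bf 330} (2004), 631--664.

\bibitem[WN19]{WN19} D. Witt Nystr\"om, {\em Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. {\bf 32} (2019), 675--689.

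\end{thebibliography}

\end{document}
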